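\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Av}{\mathbb{E}}
\newcommand{\Op}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\boxb}{\Box_b}
\newcommand{\dbarb}{\bar\partial_b}
\newcommand{\sloc}{H^s_{\mathrm{sloc}}}
\newcommand{\Ll}{\sqrt{L}/\lambda}

\title[Spectral multipliers on CR manifolds]{Spectral multipliers for the Kohn Laplacian\\ on forms on compact CR manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

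\begin{abstract}
Let $M$ be a compact CR manifold of dimension $d$ with nondegenerate Levi form. In every degree in which the Kohn Laplacian has closed range, we prove a H\"ormander multiplier theorem with critical index $d/2$, and a weak type $(1,1)$ bound for the Bochner--Riesz means of order $(d-1)/2$. The same holds for all sub-Laplacians on compact contact manifolds. The proof uses commutators with contact vector fields and needs no symmetry. We also show that nondegeneracy cannot be weakened to subellipticity: on a certain compact CR $7$-manifold, no index below half the homogeneous dimension suffices.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact connected orientable CR manifold of hypersurface type and dimension $d=2n-1\ge3$. We give it a Hermitian metric, not necessarily related to the Levi form, and the associated volume. The Kohn Laplacian $\boxb=\dbarb\dbarb^*+\dbarb^*\dbarb$ acts on $(0,j)$-forms for $0\le j\le n-1$. If the Levi form is nondegenerate, with signature $(n_+,n_-)$, then $\boxb$ is subelliptic exactly when $j\notin\{n_+,n_-\}$, and the homogeneous dimension of $M$ is $Q=d+1$.

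We ask which functions of $\boxb$ are bounded on $L^p$. By a multiplier we mean a bounded function $F$ on $[0,\infty)$ that is continuous on $(0,\infty)$. Its H\"ormander norm of order $s$ is
\[
\|F\|_{\sloc}=\sup_{t>0}\|F(t\,\cdot)\,\eta\|_{H^s(\R)},
\]
where $\eta\in C_c^\infty(0,\infty)$ is fixed and nonzero. For the Euclidean Laplacian, the critical order is half the dimension.

For subelliptic operators, general methods require $s>Q/2$, with an $L^\infty$ Sobolev norm \cite{DOS}. Street's theorem for $\boxb$ on functions \cite{St} has index $(Q+1)/2$. The index $d/2$ was first reached on Heisenberg groups, by Hebisch \cite{He} and by M\"uller and Stein \cite{MS}, and later on $\mathrm{SU}(2)$ by Cowling and Sikora \cite{CS}. Casarino, Cowling, Martini and Sikora \cite{CCMS} obtained it for $\boxb$ on the unit sphere in $\mathbb{C}^n$ when $0<j<n-1$. Martini \cite{Ma} added the two remaining degrees and proved that $d/2$ is sharp on the sphere. No bracket-generating sub-Laplacian admits a smaller index \cite{MMN}.

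More recent sharp results concern Grushin operators \cite{DM}, the wave equation on M\'etivier groups \cite{MM2}, the Engel group \cite{HY}, and $p$-dependent conditions on the Heisenberg group \cite{MNSS}. All these results rely on a group action or on separation of variables. In \cite{MM2}, even small perturbations of the Heisenberg sub-Laplacian are mentioned as a goal for future work. Our main theorem requires no symmetry.

\begin{theorem}\label{thm:main}
Suppose that the Levi form of $M$ is nondegenerate, that $0\le j\le n-1$, and that $\boxb$ has closed range on $(0,j)$-forms. If $s>d/2$ and $\|F\|_{\sloc}<\infty$, then $F(\boxb)$ is of weak type $(1,1)$ and bounded on $L^p$ for $1<p<\infty$. Its norms are at most constant multiples of $|F(0)|+\|F\|_{\sloc}$.
\end{theorem}

The range is closed whenever $\boxb$ is subelliptic. It is closed in all degrees if $M$ is strictly pseudoconvex and either $d\ge5$ or $M$ is embeddable (see \cite{Hs,Ko}). So the theorem covers, in every degree, the boundary of every smooth bounded strictly pseudoconvex domain. By \cite{Ma}, the index cannot be lowered in this generality.

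On the sphere, the Bochner--Riesz means are bounded on $L^1$ when their order exceeds $n-1$ and $0<j<n-1$ \cite[Theorem 1.2]{CCMS}. We reach the endpoint. To our knowledge this is new even for the sphere.

\begin{theorem}\label{thm:BR}
Under the same assumptions on $M$ and $j$, the operators $(1-t\boxb)_+^{(d-1)/2}$ are of weak type $(1,1)$, uniformly in $t>0$.
\end{theorem}

One would like the index to be $d/2$ whenever $\boxb$ is subelliptic, whatever the rank of the Levi form. This is false.

\begin{theorem}\label{thm:example}
There is a compact CR manifold with $d=7$ and $Q=8$, whose Levi form has everywhere one positive, one negative and one zero eigenvalue, with the following properties. On functions, $\boxb$ is a subelliptic sub-Laplacian of step two. If $1<p<2$ and $0\le s<Q(1/p-1/2)$, then $F(\boxb)$ is unbounded on $L^p$ for some multiplier with $\|F\|_{\sloc}<\infty$. In particular, the conclusion of Theorem \ref{thm:main} fails for every $s<Q/2$.
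\end{theorem}

By contrast, the threshold on a two-step stratified group is always smaller than $Q/2$ \cite{MM1}. Our example is not pseudoconvex, and we do not decide whether the index is $d/2$ on weakly pseudoconvex manifolds of finite type. Nor do we obtain $p$-dependent conditions like those of \cite{MNSS}.

As in \cite{He,CS,CCMS}, the positive results come from a weighted Plancherel estimate. We derive it from the fact that commutation with a contact vector field does not raise the horizontal order of a differential operator. Used with a local dilation field, within Mourre's method of differential inequalities \cite{Mo}, this fact bounds spectral clusters. Used with the other contact fields, it shows that waves with high frequency in the Reeb direction travel slowly. Such slow drift is familiar in dimension three \cite{Me,CHT}, and decompositions in the central frequency are standard on groups \cite{MSe,MM2}. The endpoint argument adapts those of Christ \cite{Chr} and Tao \cite{Ta}. In the example, waves move at full speed along the null directions of the Levi form, as on quasi-contact manifolds \cite{Sa}, and a hyperbolic monodromy spreads them out.

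Section 2 states a theorem for operators on contact manifolds, and Section 3 shows that it applies to $\boxb$. The cluster estimate is proved in Section 4. Section 5 contains the weighted estimate and the proofs of Theorems \ref{thm:main} and \ref{thm:BR}. The example is in Section 6.

\section{An abstract theorem on contact manifolds}

Let $M$ be a compact connected manifold of dimension $d=2m+1\ge3$, with a smooth positive measure, a contact form $\theta$ and Reeb field $T$. Put $Q=d+1$, and call the sections of $\ker\theta$ horizontal. Let $\mathcal{E}$ be a Hermitian vector bundle, on whose sections vector fields act through a unitary connection.

We write $\Op^k$ for the sums of products of a bundle map and at most $k$ horizontal vector fields; thus $T\in\Op^2$. The $L^2$ norm is $\|\cdot\|$, and $\|\cdot\|_{S^k}$ is the Sobolev norm defined by at most $k$ horizontal derivatives. Integration by parts gives
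\begin{equation}\label{eq:interp}
\|v\|_{S^k}\lesssim\lambda^{-1}\|v\|_{S^{k+1}}+\lambda\|v\|_{S^{k-1}}\qquad(\lambda\ge1).
\end{equation}

Let $L=D^*D$, where $D$ is a first-order differential operator from $\mathcal{E}$ to another Hermitian bundle that involves only horizontal derivatives. All powers of $L$ are essentially self-adjoint on smooth sections \cite{Che}. For a suitable metric on $\ker\theta$, with control distance $\varrho$, finite propagation speed holds \cite{CM}: if $F$ is even and $\widehat F$ is supported in $[-t,t]$, then $F(\sqrt L)$ enlarges supports by at most $t$.

\begin{theorem}\label{thm:abstract}
Assume that
\begin{enumerate}[(i)]
\item $\|Lv\|_{S^{2k}}\le C_k\|(1+L)^{k+1}v\|$ for all $k\ge0$ and all smooth $v$;
\item $L$ has closed range.
\end{enumerate}
Then the conclusions of Theorems \ref{thm:main} and \ref{thm:BR} hold with $L$ in place of $\boxb$.
\end{theorem}

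Every sub-Laplacian on $(M,\ker\theta)$, for any horizontal metric and any smooth measure, satisfies (i) and (ii), by the estimates of Rothschild and Stein \cite{RS}. For these operators the index $d/2$ is therefore exact, in view of \cite{MMN}.

By (i) and (ii), the spectral subspace of $L$ for a bounded interval $(0,C]$ is finite-dimensional and consists of smooth sections. Bounded multipliers supported there give operators bounded on every $L^p$. This is the only use of (ii). From now until the end of Section 5, $\lambda$ is a sufficiently large power of $2$, and $\mu,R,t,r$ are powers of $2$ unless they are variables of integration. Implicit constants are independent of these parameters and of the point $w\in M$.

Cover $M$ by finitely many Darboux charts with unitary frames of $\mathcal{E}$. By Heisenberg translation we obtain coordinates $(x,u)\in\R^{2m}\times\R$ centred at each $w$, with uniform bounds and depending measurably on $w$, in which
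\[
\theta=du-\tfrac12\sum_{i=1}^m(x_i\,dx_{i+m}-x_{i+m}\,dx_i).
\]
The Reeb field is $\partial_u$. The horizontal bundle is spanned by the left-invariant fields $X_i=\partial_{x_i}+\ell_i(x)\partial_u$, with $\ell_i$ linear. Moreover $\varrho(\cdot,w)\simeq|x|+|u|^{1/2}$, so $|B(w,t)|\simeq\min(1,t)^Q$.

Fix an even Schwartz function $\varphi\ge0$, positive on $[-4,4]$, with $\widehat\varphi$ supported in $[-1/2,1/2]$. Set $\Phi(x)=(x^2\varphi(x))^2$ and $\Phi_\lambda=\Phi(\Ll)$. Every section of $\mathcal{E}$ is a sum of terms $fe$, with $f$ scalar and $e$ in a fixed finite set of smooth sections. We fix $e$ and write
\[
\Phi_\lambda(fe)=\int_M a^wf(w)\,dw .
\]
Let $\HH_\lambda$ be the spectral subspace of $\sqrt L$ for $[\lambda/16,16\lambda]$.

\begin{lemma}\label{lem:bernstein}
If $v\in\HH_\lambda$, then $\|v\|_{S^k}\lesssim\lambda^k\|v\|$. The section $a^w$ is supported in the closed ball of radius $1/\lambda$ about $w$, and each horizontal derivative of $a^w(z)$ of order $k$, in $z$ and $w$, is $O(\lambda^{Q+k})$.
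\end{lemma}

\begin{proof}
For even $k$, apply (i) to $L^{-1}v$; for odd $k$, use \eqref{eq:interp}. Similarly $A=\lambda^{-2}L\varphi(\Ll)$ has norm $O(\lambda^k)$ from $L^2$ to $S^k$. The Sobolev inequality on dilated Darboux boxes gives $\|v\|_\infty\lesssim\sum_{k\le2d}\lambda^{Q/2-k}\|v\|_{S^k}$. Hence $\|PA\|_{2\to\infty}\lesssim\lambda^{Q/2+k}$ for $P\in\Op^k$. Since $\Phi_\lambda=AA^*$, the derivative bounds follow. The support statement is finite propagation speed.
\end{proof}

\section{The Kohn Laplacian on a nondegenerate CR manifold}

If the Levi form is nondegenerate, the real part of $T^{1,0}M\oplus T^{0,1}M$ is a contact distribution, and orientability provides a contact form. On $(0,j)$-forms, $\boxb=D^*D$ with $D=(\dbarb,\dbarb^*)$. So Theorems \ref{thm:main} and \ref{thm:BR} follow from Theorem \ref{thm:abstract} and the next proposition.

\begin{proposition}
In every degree, $\boxb$ satisfies hypothesis (i) of Theorem \ref{thm:abstract}.
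\end{proposition}

\begin{proof}
If $j\notin\{n_+,n_-\}$, Kohn's estimate $\|v\|_{H^{k+1}}\lesssim\|\boxb v\|_{H^k}+\|v\|$ holds in the ordinary Sobolev spaces. In the other degrees, there are a pseudodifferential operator $G$ of order $-1$ and type $(\frac12,\frac12)$ and an operator $S$ such that $\boxb G+S-I$ and $\boxb S$ are smoothing. See \cite[Part I, \S\S1, 3, 6, 7]{Hs} for both facts; the local operators constructed there are patched by a partition of unity. Then $\boxb^2G-\boxb$ is smoothing, and so is its adjoint. In either case $\|\boxb v\|_{H^{k+1}}\lesssim\|\boxb^2v\|_{H^k}+\|v\|$, whence
\begin{equation}\label{eq:isotropic}
\|\boxb v\|_{H^k}\lesssim\|(1+\boxb)^{k+1}v\| .
\end{equation}

The principal symbol of $\boxb$ is scalar, so $\boxb=L_0+AT$ modulo $\Op^1$, where $L_0$ is a horizontal connection Laplacian and $A$ is a bundle map. Since $[T,\Op^k]\subseteq\Op^k$, we have $L_0T^l=T^l\boxb-AT^{l+1}$ modulo $\Op^{2l+1}$. Apply the estimate $\|v\|_{S^{i+2}}\lesssim\|L_0v\|_{S^i}+\|v\|_{S^{i+1}}$ of \cite{RS} to $T^lv$. For $0\le l<k$ this gives
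\[
\|T^lv\|_{S^{2k-2l}}\lesssim\|\boxb v\|_{S^{2k-2}}+\|T^{l+1}v\|_{S^{2k-2l-2}}+\|v\|_{S^{2k-1}} .
\]
Chaining these inequalities and absorbing the last term by \eqref{eq:interp}, we find that
\[
\|v\|_{S^{2k}}\lesssim\|\boxb v\|_{S^{2k-2}}+\|v\|_{H^k}.
\]
Replace $v$ by $\boxb v$. Then (i) follows from \eqref{eq:isotropic} by induction on $k$.
\end{proof}

\section{Commutators and spectral clusters}

We return to the setting of Theorem \ref{thm:abstract}. For each real $f\in C^\infty(M)$ there is a unique vector field $V_f$ that preserves $\ker\theta$ and satisfies $\theta(V_f)=f$. It has the form
\[
V_f=fT+Y_f,\qquad Y_f\text{ horizontal},
\]
and $V_1=T$. Its brackets with horizontal fields are horizontal, so
\begin{equation}\label{eq:orders}
[V_f,L]\in\Op^2,\qquad [f,L]\in\Op^1 .
\end{equation}
Also $V_f^*+V_f$ is a function. All functions $f$ below lie in a bounded subset of $C^\infty(M)$. Cutting off the function $2u$ in the chart centred at $w$, we obtain such a field $Z$ that equals the dilation field $\sum x_i\partial_{x_i}+2u\partial_u$ near $w$.

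Fix an embedding $(f_1,\dots,f_N)$ of $M$ in $\R^N$. Our weight is
\[
\omega_w(z)=\sum_i|f_i(z)-f_i(w)|,
\]
which is comparable to a Riemannian distance. Since $\omega_w\gtrsim|x|$ near $w$ and $3/2<2m$,
\begin{equation}\label{eq:weight}
\int_{B(w,Ct)}\omega_w^{-3/2}\lesssim\min(1,t)^{Q-3/2}.
\end{equation}

Let $\Psi=\psi(\Ll)$, where $\psi\in C_c^\infty(1/8,8)$ is real and equals $1$ on $[1/4,4]$.

\begin{lemma}\label{lem:comm}
On smooth sections, $\|[V_f,\Psi]v\|\lesssim\|v\|$ and $\|[f,\Psi]v\|\lesssim\lambda^{-1}\|v\|$.
\end{lemma}

\begin{proof}
Let $P$ be $V_f$ or $f$, and let $k$ be $2$ or $1$ accordingly. For $v\in\HH_\lambda$,
\begin{equation}\label{eq:duhamel}
[P,e^{isL}]v=i\int_0^se^{i\sigma L}[P,L]e^{i(s-\sigma)L}v\,d\sigma .
\end{equation}
Write $\Psi$ as an integral of the operators $e^{isL/\lambda^2}$ against a Schwartz function. By \eqref{eq:orders} and Lemma \ref{lem:bernstein}, $[P,\Psi]$ has norm $O(\lambda^{k-2})$ on $\HH_\lambda$. Choose a similar cutoff $\Psi'$, with range in $\HH_\lambda$, such that $\Psi=\Psi\Psi'$. Then $[P,\Psi]=[P,\Psi]\Psi'+\Psi[P,\Psi']$. The first term has just been estimated, and the second is the adjoint of $-[P^*,\Psi']\Psi$, which is estimated in the same way.
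\end{proof}

Let $\lambda\le\mu\le\lambda^2$. A \emph{$\mu$-bump} at $w$ is a section $b$ supported where $|x|\lesssim1/\lambda$ and $|u|\lesssim1/\mu$, such that
\[
|\partial_x^\alpha\partial_u^kb|\lesssim_{\alpha,k}\lambda^{2m+|\alpha|}\mu^{1+k}.
\]
Thus $\|b\|\lesssim(\lambda^{2m}\mu)^{1/2}$. If $f(w)=0$, then $f=O(1/\lambda)$ on the support of $b$. It follows that $Zb$, $\lambda fb$ and $\lambda^{-1}V_fb$ are again $\mu$-bumps; for the last of these we use $\mu\le\lambda^2$.

\begin{proposition}\label{prp:cluster}
For every $\mu$-bump $b$ and every $E\in\R$,
\[
\|\mathbf 1_{[E,E+\lambda]}(L)\Psi b\|^2\lesssim\lambda^{2m-1}\mu .
\]
\end{proposition}

\begin{proof}
We may assume that $E\simeq\lambda^2$. Put $h=\Psi b$ and $B=\|h\|+\|Zh\|+\lambda\|\omega_wh\|$. By Lemma \ref{lem:comm}, $B^2\lesssim\lambda^{2m}\mu$. For $\zeta=E+i\epsilon$ with $\lambda\le\epsilon\le\lambda^2$, define
\[
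v=(L-\zeta)^{-1}h,\qquad v'=(L-\bar\zeta)^{-1}h,\qquad\Theta(\zeta)=\langle v,h\rangle .
\]
Then $v,v'\in\HH_\lambda$, $\ \|v\|^2=\|v'\|^2=\epsilon^{-1}\operatorname{Im}\Theta$, and $\Theta'(\zeta)=\langle v,v'\rangle$. Further,
\begin{equation}\label{eq:virial}
\langle Lv,v'\rangle=\langle h,v'\rangle+\zeta\Theta'(\zeta),\qquad
\langle[L,Z]v,v'\rangle=\langle v,Z^*h\rangle-\langle Zh,v'\rangle .
\end{equation}

Near $w$ we have $[X_i,Z]=X_i$, and $Z$ vanishes at $w$. Hence $[L,Z]=2L+\mathcal R$, where the second-order coefficients of $\mathcal R\in\Op^2$ vanish at $w$. By Lemma \ref{lem:bernstein},
\[
|\langle\mathcal Rv,v'\rangle|\lesssim\lambda^2\|v\|\,\|\omega_wv'\|+\lambda\|v\|^2 .
\]
The identity $(L-\bar\zeta)(fv')=fh+[L,f]v'$, with $f=f_i-f_i(w)$, shows that
\[
\|\omega_wv'\|\lesssim\epsilon^{-1}\bigl(\|\omega_wh\|+\lambda\|v\|\bigr).
\]
Inserting these bounds in \eqref{eq:virial}, we get
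\[
\lambda^2|\Theta'|\lesssim B\|v\|+\lambda^3\epsilon^{-1}\|v\|^2\le B\epsilon^{-1/2}|\Theta|^{1/2}+\lambda^3\epsilon^{-2}|\Theta| .
\]
Therefore
\[
|\Theta'|\lesssim\bigl(\lambda^{-1}\epsilon^{-1/2}+\lambda\epsilon^{-2}\bigr)\bigl(|\Theta|+\lambda^{-2}B^2\bigr).
\]
The first factor has integral at most $3$ over $[\lambda,\lambda^2]$, and $|\Theta|\le\lambda^{-2}B^2$ when $\epsilon=\lambda^2$. By Gronwall's inequality, $|\Theta(E+i\lambda)|\lesssim\lambda^{-2}B^2$. Finally, $\|\mathbf 1_{[E,E+\lambda]}(L)h\|^2\le2\lambda\operatorname{Im}\Theta(E+i\lambda)$.
\end{proof}

By Lemma \ref{lem:bernstein}, $a^w$ is a $\lambda^2$-bump. We split it according to its frequency in $u$. Fix $\phi\in C_c^\infty(-1,1)$ with integral $1$. For $\lambda\le\mu<\lambda^2$, let $a^w_{\le\mu}$ be the convolution of $a^w$ with $\mu\phi(\mu\,\cdot)$ in the variable $u$, and let $a^w_{\le\lambda^2}=a^w$. For $\lambda<\mu\le\lambda^2$, put $a^w_\mu=a^w_{\le\mu}-a^w_{\le\mu/2}$.

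Both $a^w_{\le\mu}$ and $a^w_\mu$ are $\mu$-bumps, and the latter has integral zero on each line parallel to the $u$-axis. Taking its primitive in $u$, we find $\mu$-bumps $b$ and $b'$ such that
\begin{equation}\label{eq:primitive}
\mu a^w_\mu=Tb+b';
\end{equation}
the term $b'$ comes from the connection.

\section{Weighted Plancherel estimates}

\begin{proposition}\label{prp:plancherel}
Let $t\ge1$. Let $G$ be supported in $[1/4,4]$, with $\|G\|_2\le1$ and $\|G\|_{H^2}\lesssim(\lambda t)^2$, and put $U=G(\Ll)$. Then
\begin{align}
\|Ub\|&\lesssim t^{1/2}(\lambda^{2m}\mu)^{1/2}\qquad\text{for every $\mu$-bump $b$},\label{eq:P0}\\
\|\omega_wUa^w_\mu\|&\lesssim t^{3/2}\,\frac\lambda\mu\,(\lambda^{2m}\mu)^{1/2}.\label{eq:P1}
\end{align}
\end{proposition}

\begin{proof}
Write $U=\int g(s)e^{isL/\lambda}\,ds$. By Plancherel's theorem, $\|(1+s^2/t^2)g\|_2\lesssim\lambda^{1/2}$. So the numbers $\gamma_l=\|g\|_{L^2(l,l+1)}$, $l\in\Z$, satisfy
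\begin{equation}\label{eq:gamma}
\sum_l\gamma_l\lesssim\lambda^{1/2}t^{1/2},\qquad\sum_l(1+|l|)\gamma_l\lesssim\lambda^{1/2}t^{3/2}.
\end{equation}
If $g_0$ is supported in an interval of length $1$, then $\sum_{k\in\Z}\sup_{[k,k+1]}|\widehat{g_0}|^2\lesssim\|g_0\|_2^2$. Proposition \ref{prp:cluster} then gives
\begin{equation}\label{eq:smoothing}
\Bigl\|\int g_0(s)e^{isL/\lambda}\Psi b\,ds\Bigr\|\lesssim(\lambda^{2m-1}\mu)^{1/2}\|g_0\|_2 .
\end{equation}
Since $U=U\Psi$, this proves \eqref{eq:P0}.

Now let $V$ be one of the fields $V_f$. By \eqref{eq:duhamel} and Fubini's theorem,
\[
[V,U]\Psi b=\frac i\lambda\int_\R\operatorname{sgn}(\sigma)\,e^{i\sigma L/\lambda}[V,L]e^{-i\sigma L/\lambda}\Bigl(\int_{s/\sigma>1}g(s)e^{isL/\lambda}\Psi b\,ds\Bigr)d\sigma .
\]
The inner integral lies in $\HH_\lambda$, where $[V,L]$ has norm $O(\lambda^2)$. By \eqref{eq:smoothing}, its norm is at most a multiple of $(\lambda^{2m-1}\mu)^{1/2}\sum_{|l|+1\ge|\sigma|}\gamma_l$. Next, $[V,U]b=[V,U]\Psi b+U[V,\Psi]b$, and the last term is $O(\|g\|_1\|b\|)$ by Lemma \ref{lem:comm}. Using \eqref{eq:gamma}, we conclude that
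\begin{equation}\label{eq:VU}
\|[V,U]b\|\lesssim\lambda t^{3/2}(\lambda^{2m}\mu)^{1/2}.
\end{equation}

Take $f=f_i-f_i(w)$. Since $fT=V_f-Y_f$, formula \eqref{eq:primitive} gives
\[
\mu fUa^w_\mu=UV_fb+[V_f,U]b-Y_fUb-f[T,U]b+fUb'.
\]
Every term is bounded by the right-hand side of \eqref{eq:VU}. For the first, apply \eqref{eq:P0} to the bump $\lambda^{-1}V_fb$. For the second and fourth, use \eqref{eq:VU}. For the third and fifth, use Lemma \ref{lem:bernstein} and \eqref{eq:P0}. Summing over $i$ proves \eqref{eq:P1}.
\end{proof}

Let $F$ be an even continuous function supported where $1/2\le|x|\le2$. Take its inhomogeneous Littlewood--Paley decomposition $F=\sum_{R\ge1}F_R$, in which $F_R$ is even and $\widehat{F_R}$ is supported in $[-R,R]$. Put
\[
\beta_R=R^{d/2}\|F_R\|_2+R^{-1}\|F\|_\infty .
\]
Fix $\chi\in C_c^\infty(1/4,4)$ equal to $1$ on $[1/3,3]$.

\begin{lemma}\label{lem:L1}
Let $t=R/\lambda$. Then
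\begin{align}
\|F_R(\Ll)a^w_\mu\|_1&\lesssim(t\mu/\lambda)^{-1/4}\beta_R\qquad\text{if }\mu\ge\lambda/t,\label{eq:gain}\\
\|F_R(\Ll)a^w\|_1&\lesssim\beta_R .\label{eq:total}
\end{align}
\end{lemma}

\begin{proof}
Let $\mu\ge\lambda/t$. Then $\mu^{-1/2}\le t$, because $\lambda t\ge1$. So $\mu$-bumps, and their images under $F_R(\Ll)$, are supported in $B(w,Ct)$, and it suffices to estimate $L^1$ norms over that ball.

On $[0,\infty)$ we have $|(1-\chi)F_R|\lesssim_NR^{-N}\|F\|_\infty$. By the Cauchy--Schwarz inequality, this part of $F_R$ contributes $O(R^{Q/2-N}\|F\|_\infty)$. That is admissible, since $t\mu/\lambda\le R$.

To $\chi F_R/\|F_R\|_2$ we apply Proposition \ref{prp:plancherel}, with $t_+=\max(1,t)$ in place of $t$ and an inessential constant factor. By H\"older's inequality,
\[
\|\omega_w^{3/4}(\chi F_R)(\Ll)a^w_\mu\|\lesssim t_+^{5/4}\lambda^{d/2}(\lambda/\mu)^{1/4}\|F_R\|_2 .
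\]
By \eqref{eq:weight}, passing to the $L^1$ norm costs a factor $\min(1,t)^{d/2-1/4}$. As $5/4\le d/2-1/4$, we obtain \eqref{eq:gain}.

For $\mu_0=\lambda\max(1,1/t)$, estimate \eqref{eq:P0} bounds the contribution of $\chi F_R$ and $a^w_{\le\mu_0}$ by a multiple of
\[
\min(1,t)^{Q/2}\,t_+^{1/2}(\lambda^{2m}\mu_0)^{1/2}\|F_R\|_2\le R^{d/2}\|F_R\|_2 .
\]
Adding \eqref{eq:gain} over $\mu>\mu_0$ gives \eqref{eq:total}.
\end{proof}

In particular, $\|F(\Ll)\Phi_\lambda\|_{1\to1}\lesssim\sum_R\beta_R$. Applying this to $F/\Phi$, we get
\begin{equation}\label{eq:compact}
\|F(\Ll)\|_{1\to1}\lesssim\|F\|_{H^s}\qquad(s>d/2).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:abstract}: H\"ormander multipliers]
The H\"ormander condition is preserved by the substitution $x\mapsto x^2$, so we consider $F(\sqrt L)$, with $|F(0)|+\|F\|_{\sloc}\le1$. After subtracting a multiple of the identity and an operator of finite rank, we may suppose that $F$ vanishes on a long interval $[0,C]$. A dyadic partition of unity gives
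\[
F(\sqrt L)=\sum_\lambda F^\lambda(\Ll)\Phi_\lambda ,
\]
where the $F^\lambda$ are even, supported where $1/2\le|x|\le2$, and uniformly bounded in $H^s$. For each of them $\beta_R\lesssim R^{-\delta}$, where $\delta=\min(1,s-d/2)$.

Put $K_\lambda^w=F^\lambda(\Ll)a^w$, and let $\varrho(w,w')\le r$. If $\lambda r\le1$, then \eqref{eq:compact} and Lemma \ref{lem:bernstein} give
\[
\|K_\lambda^w-K_\lambda^{w'}\|_1\lesssim\|a^w-a^{w'}\|_1\lesssim\lambda r .
\]
If $\lambda r>1$, the Littlewood--Paley pieces with $R\le\lambda r$ contribute nothing outside $B(w,3r)$, either to $K_\lambda^w$ or to $K_\lambda^{w'}$. By \eqref{eq:total},
\[
\int_{M\setminus B(w,3r)}\bigl(|K_\lambda^w|+|K_\lambda^{w'}|\bigr)\lesssim\sum_{R>\lambda r}\beta_R\lesssim(\lambda r)^{-\delta}.
\]
Hence the partial sums in $\lambda$ satisfy H\"ormander's integral condition uniformly. They are uniformly bounded and strongly convergent on $L^2$. The Calder\'on--Zygmund theorem \cite{CW} gives weak type $(1,1)$, and the $L^p$ bounds follow by interpolation and duality.
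\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abstract}: Bochner--Riesz means]
The order of the means is $m$, and they may be written as $(1-L/(\kappa\lambda)^2)_+^m$ with $3/4\le\kappa<3/2$. The smooth part of the multiplier is covered by the result just proved, and bounded values of $\lambda$ give operators of finite rank. It remains to treat $F(\Ll)\Phi_\lambda$, where $F$ is $(\kappa-|x|)_+^m$ times an even smooth function supported where $1/2\le|x|\le2$. For such $F$,
\begin{equation}\label{eq:BRpieces}
|F_R(x)|+R^{-1}|F_R'(x)|\lesssim R^{-m}(1+R|x-\kappa|)^{-4}\qquad(x\ge0),
\end{equation}
and so $\beta_R\lesssim1$.

Let $f\in L^2$ be scalar; we omit the section $e$ from the notation. As $M$ is compact, we need only consider heights $\alpha\ge C\|f\|_1$. Make a Calder\'on--Zygmund decomposition $f=g+\sum_i f_i$, with $\|g\|^2\lesssim\alpha\|f\|_1$. Here $f_i$ is supported in a ball $B_i$ of dyadic radius $r_i\le1$, the balls have bounded overlap, and
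\[
\|f_i\|_1\lesssim\alpha|B_i|,\qquad\sum_i|B_i|\lesssim\|f\|_1/\alpha .
\]
The function $g$ is handled by the $L^2$ bound. So is $\Phi_\lambda\sum_{\lambda r_i\le1}f_i$, which is $O(\alpha)$ pointwise and $O(\|f\|_1)$ in $L^1$, by Lemma \ref{lem:bernstein}.

Consider an index $i$ with $R=\lambda r_i>1$. Put $G_R=\sum_{R'>R}F_{R'}$ and
\[
h_i=\int a^w_{\le\lambda/r_i}f_i(w)\,dw .
\]
The section $(F-G_R)(\Ll)\Phi_\lambda f_i$ is supported in a fixed dilate $CB_i$ and may be discarded. By \eqref{eq:gain},
\[
\|G_R(\Ll)(\Phi_\lambda f_i-h_i)\|_1\lesssim\|f_i\|_1\sum_{t>r_i}\ \sum_{\mu>\lambda/r_i}(t\mu/\lambda)^{-1/4}\lesssim\|f_i\|_1 .
\]

We estimate the remaining terms $G_R(\Ll)h_i$ in $L^2$, after making the multipliers vanish at $\kappa$, as in \cite{Ta}. Let $J=(1+x^2)^{-1}*\varphi$, and define
\[
J_R(x)=J(R(x-\kappa))+J(R(x+\kappa)),\qquad
\widetilde G_R=G_R-G_R(\kappa)\,J_R^2/J_R(\kappa)^2 .
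\]
The functions $J_R$ and $J_R^2$ are even, with Fourier transforms supported in $[-R,R]$. So replacing $G_R$ by $\widetilde G_R$ changes $G_R(\Ll)h_i$ only in $CB_i$.

Let $x\ge0$ and $\Delta=R|x-\kappa|$. Then $J_R(x)\simeq(1+\Delta)^{-2}$. Summing \eqref{eq:BRpieces}, and using $m\ge1$, we get $|G_R(x)|\lesssim R^{-m}(1+\Delta)^{-4}$ and $|G_R(x)-G_R(\kappa)|\lesssim R^{-m}\Delta^{1/2}$. Hence
\[
|\widetilde G_R(x)|\lesssim R^{-m}\min(\Delta^{1/2},\Delta^{-2})\,J_R(x).
\]
The squares of these minima have a bounded sum over $R$. For fixed $R$, the sections $J_R(\Ll)h_i$ with $\lambda r_i=R$ are supported in the balls $CB_i$, which have bounded overlap. Consequently
\[
\Bigl\|\sum_{\lambda r_i>1}\widetilde G_{\lambda r_i}(\Ll)h_i\Bigr\|^2\lesssim\sum_{\lambda r_i>1}(\lambda r_i)^{-2m}\|J_{\lambda r_i}(\Ll)h_i\|^2 .
\]
Since $R\le\lambda$, we may apply \eqref{eq:P0} with $t=1$ to $R^{1/2}\chi J_R$, while $(1-\chi)J_R=O(R^{-2})$ on $[0,\infty)$. Thus
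\[
\|J_R(\Ll)a^w_{\le\lambda/r_i}\|^2\lesssim R^{-1}\lambda^{2m+1}/r_i=R^{2m}r_i^{-Q}.
\]
The sum above is therefore at most $C\sum_ir_i^{-Q}\|f_i\|_1^2\lesssim\alpha\|f\|_1$. Chebyshev's inequality completes the proof.
\end{proof}

\section{A manifold with degenerate Levi form}

Let $\T=\R/\Z$. For $v=(x,y)$ and $v'=(x',y')$ in $\R^2\times\R^2$, put $\varsigma(v,v')=x\cdot y'-y\cdot x'$. Let $\G=\R^4\times\T$ be the reduced Heisenberg group, with product
\[
(v,u)(v',u')=(v+v',\,u+u'+\tfrac12\varsigma(v,v'))
\]
and left-invariant fields $X_j=\partial_{x_j}-\frac12y_j\partial_u$ and $Y_j=\partial_{y_j}+\frac12x_j\partial_u$, $j=1,2$.

Let $\Lambda=\{2^{-1/4}(a,a^\dagger):a\in\Z[\sqrt2]^2\}$, where $\dagger$ is Galois conjugation. Since $\varsigma(\Lambda,\Lambda)\subseteq2\Z$, the lattice $\Lambda$ is a subgroup of $\G$. It is invariant under the automorphism $\alpha(x,y,u)=(e^\ell x,e^{-\ell}y,u)$, where $e^\ell=3+2\sqrt2$. Put $N=\Lambda\backslash\G$, and let $M$ be the quotient of $N\times\R\times\T$ by
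\[
(g,z,z')\mapsto(\alpha g,z+\ell,z').
\]
This is a circle bundle over a solvmanifold of the kind studied by Nakamura \cite{Na}.

The fields $\partial_z$, $\partial_{z'}$, $e^zX_j$, $e^{-z}Y_j$ and $\partial_u$ descend to $M$, and we declare them orthonormal. Let $T^{0,1}M$ be spanned by
\[
\bar Z_0=\partial_z+i\partial_{z'},\qquad\bar Z_1=e^z(X_1+iX_2),\qquad\bar Z_2=e^{-z}(Y_1+iY_2).
\]
This bundle is involutive, since $[\bar Z_0,\bar Z_1]=\bar Z_1$, $[\bar Z_0,\bar Z_2]=-\bar Z_2$ and $[\bar Z_1,\bar Z_2]=0$. The only nonzero entries of the Levi form come from $[Z_1,\bar Z_2]=2\partial_u$ and its conjugate. So its eigenvalues have the signs stated in Theorem \ref{thm:example}. On functions,
\[
2\boxb=L=-\partial_z^2-\partial_{z'}^2+L_z,\qquad L_z=-\sum_j\bigl(e^{2z}X_j^2+e^{-2z}Y_j^2\bigr),
\]
a sub-Laplacian of step two with $d=7$ and $Q=8$.

We construct approximate solutions of the Schr\"odinger equation from ground states of $L_z$. For $0<\nu\in2\pi\Z$, define
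\[
e_\nu=\frac{\exp\bigl(-\nu q+i\nu(u+\frac12x\cdot y\tanh z)\bigr)}{\cosh z},\qquad q=\frac{e^{-z}|x|^2+e^z|y|^2}{4\cosh z}.
\]

\begin{lemma}\label{lem:gauss}
We have $L_ze_\nu=2\nu e_\nu$ and $L_z\partial_ze_\nu=6\nu\,\partial_ze_\nu$. Moreover $\|\partial_z^ke_\nu\|_{L^2(\G)}\lesssim_k1/\nu$, uniformly in $z$.
\end{lemma}

\begin{proof}
Let $C_j^\pm=e^zX_j\pm ie^{-z}Y_j$. On functions with frequency $\nu$ in $u$, we have $L_z=2\nu-\sum_jC_j^+C_j^-$ and $[L_z,C_j^+]=2\nu C_j^+$. Differentiation gives $C_j^-e_\nu=0$, $\ C_j^+e_\nu=-\nu(x_j+iy_j)e_\nu/\cosh z$, and
\[
\partial_ze_\nu=\Bigl(\frac{\nu\sum_j(x_j+iy_j)^2}{4\cosh^2z}-\tanh z\Bigr)e_\nu=\frac1{4\nu}\sum_j(C_j^+)^2e_\nu .
\]
This proves the two eigenvalue equations. It also shows that $|\partial_z^ke_\nu|\lesssim(1+\nu q)^k|e_\nu|$, and the norm bound follows by a Gaussian integration.
\end{proof}

To pass from $\G$ to $N$, we periodise about a random point. For $\xi$ in a fundamental domain $\mathcal F\subset\R^4$ of $\Lambda$, and rapidly decreasing $k$ on $\G$, put
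\[
\PP_\xi k(g)=\sum_{\gamma\in\Lambda}k\bigl((\xi,0)^{-1}\gamma g\bigr).
\]
The map $\PP_\xi$ commutes with left-invariant fields and does not increase $L^1$ norms. We write $\Av$ for the mean over $\xi\in\mathcal F$.

\begin{lemma}\label{lem:period}
If $\int_\T k\,du=0$, then $\Av\|\PP_\xi k\|_2^2=\|k\|_2^2$. Further,
\[
\Av\|\PP_\xi k\|_1\ge\|k\|_1-\int_{\mathcal F}\Bigl(\sum_{\gamma\in\Lambda}\int_\T|k(v+\gamma,u)|^{1/2}\,du\Bigr)^2dv .
\]
\end{lemma}

\begin{proof}
Parametrise $N$ by $g=(\xi,0)(v,u)$, with $v\in\mathcal F$ and $u\in\T$. The term of index $\gamma$ is then $k(v+\gamma,\vartheta_\gamma)$, where $\vartheta_\gamma=u+\frac12\varsigma(\gamma,v)+\varsigma(\gamma,\xi)$. For fixed $v$ and uniformly distributed $(u,\xi)$, the angles $\vartheta_\gamma$ are uniform and pairwise independent, because $\varsigma(\gamma-\gamma',\cdot)$ defines a nontrivial character of $\R^4/\Lambda$ when $\gamma\ne\gamma'$. This gives the identity. The inequality follows by integrating
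\[
\Bigl|\sum_\gamma c_\gamma\Bigr|\ge\sum_\gamma|c_\gamma|-\sum_{\gamma\ne\gamma'}|c_\gamma c_{\gamma'}|^{1/2},
\]
which one checks by singling out the largest term.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Let $\epsilon>0$ be a small constant, to be fixed below, and let $\lambda\to\infty$. Define $z_*>0$ by $\cosh z_*=\epsilon\lambda^3$, and put
\[
\tau_*=z_*/(2\lambda)\simeq\lambda^{-1}\log\lambda,\qquad\sigma=\lambda^{-1}\log^2\lambda .
\]

\emph{Step 1: an approximate solution.}
Let $f(\tau,z,z')$ solve $(i\partial_\tau+\partial_z^2+\partial_{z'}^2)f=0$ on $\R^2$, with initial value $\sigma^{-1}\exp(i\lambda z-(z^2+z'^2)/(2\sigma^2))$. Its modulus is a Gaussian with centre $(2\lambda\tau,0)$ and width $(\sigma^2+4\tau^2/\sigma^2)^{1/2}$. This width is $O(1/\log\lambda)$ for $0\le\tau\le\tau_*$. So we may cut $f$ off smoothly to the disc of radius $1/4$ about its centre, at the cost of errors that decay faster than any power of $\lambda$. We keep the name $f$. Its spatial derivatives of order $k$ are $O(\lambda^k)$ in $L^2$, and
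\[
\|f(0)\|_1\simeq\sigma,\qquad\|f(\tau_*)\|_1\simeq1/\log\lambda .
\]

Fix a nonzero $\chi_0\ge0$ in $C_c^\infty(1,2)$, and set $c_\nu=\lambda\chi_0(\nu/\lambda^2)e^{-2i\nu\tau}$. On $\G\times\R^2$ define
\[
k=\sum_\nu c_\nu e_\nu,\qquad W=fk+\sum_\nu\frac{c_\nu}{2\nu}\,\partial_zf\,\partial_ze_\nu .
\]
By Lemma \ref{lem:gauss}, the terms in $\partial_zf\,\partial_ze_\nu$ cancel in $(i\partial_\tau-L)W$. Up to the cutoff error, what remains is
\[
\sum_\nu c_\nu\Bigl(f\,\partial_z^2e_\nu+\frac1\nu\,\partial_z^2f\,\partial_z^2e_\nu+\frac1{2\nu}\,\partial_zf\,\partial_z^3e_\nu\Bigr).
\]
Terms with different $\nu$ are orthogonal. Hence, for $0\le\tau\le\tau_*$,
\begin{equation}\label{eq:approx}
\|fk\|_2+\lambda\|W-fk\|_2+\lambda^{-2}\|L(fk)\|_2+\|(i\partial_\tau-L)W\|_2\lesssim1 .
\end{equation}

Apply $\PP_\xi$ for each $(z,z')$. Because $f$ is supported in a small disc, the resulting functions descend to $M$ with the same norms. Let $v_\xi$ and $v_\xi^*$ be the functions so obtained from $fk$ at the times $0$ and $\tau_*$. By \eqref{eq:approx}, Lemma \ref{lem:period} and Duhamel's formula,
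\begin{equation}\label{eq:close}
\Av\|v_\xi\|_2\lesssim1,\qquad\Av\|Lv_\xi\|_2\lesssim\lambda^2,\qquad\Av\|e^{-i\tau_*L}v_\xi-v_\xi^*\|_2\lesssim\lambda^{-1}\log\lambda .
\end{equation}

\emph{Step 2: the $L^1$ norms.}
Let $\vartheta$ be the distance from $u+\frac12x\cdot y\tanh z-2\tau$ to $\Z$. Summation by parts gives, for every $A$,
\[
|k|\lesssim_A\frac{\lambda^3}{\cosh z}(1+\lambda^2q)^{-A}(1+\lambda^2\vartheta)^{-A}.
\]
Conversely, $|k|\gtrsim\lambda^3/\cosh z$ when $\lambda^2q\le1$ and $\lambda^2\vartheta$ is small. The ellipsoid $\{\lambda^2q\le1\}\subset\R^4$ has volume comparable to $\lambda^{-4}\cosh^2z$. Therefore $\|k\|_{L^1(\G)}\simeq\lambda^{-3}\cosh z$. In particular $\|v_\xi\|_1\lesssim\lambda^{-4}\log^2\lambda$, and by \eqref{eq:close} and H\"older's inequality,
\begin{equation}\label{eq:input}
\Av\|v_\xi\|_p\lesssim(\lambda^{-4}\log^2\lambda)^{2/p-1}.
\end{equation}

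Now let $|z-z_*|\le1/4$, so that $\|k\|_{L^1(\G)}\simeq\epsilon$. A suitable power of $\alpha$ preserves $\Lambda$ and makes the ellipsoid comparable to a ball of radius $(\epsilon\lambda)^{1/2}\ge1$. Hence $\sum_\gamma(1+\lambda^2q(v+\gamma))^{-3}\lesssim\epsilon^2\lambda^2$, uniformly in $v$, and
\[
\sum_\gamma\int_\T|k(v+\gamma,u)|^{1/2}\,du\lesssim\epsilon^{-1/2}\lambda^{-2}\cdot\epsilon^2\lambda^2=\epsilon^{3/2}.
\]
Lemma \ref{lem:period} gives $\Av\|\PP_\xi k\|_1\ge c\epsilon-C\epsilon^3$, with $c$ and $C$ independent of $\epsilon$. We fix $\epsilon$ so that this is positive. Integrating against $|f(\tau_*)|$, we obtain
\begin{equation}\label{eq:output}
\Av\|v_\xi^*\|_1\gtrsim1/\log\lambda .
\end{equation}

\emph{Step 3: the multiplier.}
Take $\phi_0\in C_c^\infty(\R)$ equal to $1$ near $0$, and put
\[
F(E)=e^{-i\tau_*E}\phi_0\bigl(E/(\lambda\log\lambda)^2\bigr).
\]
Then $\|F\|_\infty+\|F\|_{\sloc}\lesssim(\lambda\log^3\lambda)^s$. By \eqref{eq:close}, $\Av\|F(L)v_\xi-v_\xi^*\|_2\lesssim\log^{-2}\lambda$. Since $M$ has finite measure, \eqref{eq:output} implies that $\Av\|F(L)v_\xi\|_p\gtrsim1/\log\lambda$. Comparing this with \eqref{eq:input}, we conclude that
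\[
\|F(L)\|_{p\to p}\gtrsim\lambda^{8(1/p-1/2)}\log^{-3}\lambda .
\]
If $s<8(1/p-1/2)$, no estimate $\|F(L)\|_{p\to p}\lesssim\|F\|_\infty+\|F\|_{\sloc}$ can therefore hold. The closed graph theorem yields a single multiplier for which $F(L)$ is unbounded on $L^p$. By interpolation with $L^2$, this operator is not of weak type $(1,1)$ either. Letting $p\to1$ covers all $s<4$.
\end{proof}

\begin{remark}
The multipliers in Step 3 obey the same bound when $H^s$ is replaced by the $L^\infty$ Sobolev space of order $s$. In that scale, $s>Q/2$ is sufficient by \cite{DOS}, so the threshold on this manifold is exactly $Q/2$.
\end{remark}

\end{document}
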